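\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\at}{\mathrm{at}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}

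\begin{document}

\title[Embedding of infinitely divisible measures]
{Embedding of infinitely divisible measures (the almost connected case)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Infinitely divisible measure, embedding problem, convolution semigroup, almost connected group, root of unity}
\subjclass[2020]{60B15, 60E07, 22D05, 43A05}

\begin{abstract}
We prove that every infinitely divisible probability measure on an almost connected, second countable, locally compact group is a translate of a measure that embeds in a continuous convolution semigroup. On a Lie group with finitely many components no translation is needed. Almost connectedness cannot be dropped, even for one-dimensional Lie groups. The proof resembles in outline a scheme used by Ptak and Shalit in dilation theory. Its main obstacle, the action of the component group on the center of the identity component, is overcome by means of linear relations among roots of unity.
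\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a locally compact group; all our groups are second countable. Let $P(G)$ be the set of Borel probability measures on $G$, with the weak topology and with convolution as the product. A measure $\mu\in P(G)$ is \emph{infinitely divisible} if for every $N\geq1$ there is $\nu\in P(G)$ with $\nu^N=\mu$. A \emph{continuous convolution semigroup} is a continuous map $t\mapsto\mu_t$ from $[0,\infty)$ to $P(G)$ such that
$$\mu_s\mu_t=\mu_{s+t},\qquad s,t\geq0 .$$
The idempotent $\mu_0$ need not be a point mass. We call $\mu$ \emph{embeddable} if $\mu=\mu_1$ for such a semigroup.

The \emph{embedding problem} asks whether infinitely divisible measures are embeddable, as they are on $\R^n$ by the L\'evy--Khintchine formula. Outside the class of Lie groups one must allow a translation, since a point of a solenoid need not lie on a one-parameter subgroup. For the background see \cite[Chapter III]{Heyer}.

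Parthasarathy \cite{ParEmb} treated compact groups. Dani and McCrudden, building on \cite{DM88}, solved the problem for connected Lie groups that have a finite dimensional representation with discrete kernel \cite{DM92,DM07}. The remaining difficulty comes from normal tori, such as the center of the Heisenberg group modulo a central lattice. Some groups of this kind were handled in \cite{DMW}. The strongest published result known to us is due to Dani, Guivarc'h and Shah \cite{DGS}. It concerns central extensions $G$ of almost algebraic groups in which the identity component of the kernel is a torus $T$. They embed $\mu$ provided that its image in $G/T$ has no nontrivial idempotent factor, and they remove this proviso for certain groups. In these works the torus is central.

In this paper we settle the problem for all \emph{almost connected} groups, that is, groups for which $G/G^0$ is compact, where $G^0$ is the identity component. We show that on such a group every infinitely divisible measure is a translate of an embeddable one, and that it is itself embeddable if $G$ is a Lie group (Theorem \ref{thm:main}). We also give an infinitely divisible measure on a one-dimensional Lie group, with infinitely many components, no translate of which is embeddable (Theorem \ref{thm:example}).

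Our plan resembles the one by which Shalit \cite{Shalit}, using ideas of Ptak \cite{Ptak} and SeLegue \cite{SeLegue}, dilated pairs of CP-semigroups. One solves a discrete problem on finer and finer grids, without asking the solutions to be compatible. A diagonal limit gives a semigroup over a dense set of times, and continuity is obtained last. The same outline underlies the classical root compactness method \cite{Heyer}. In \cite{Shalit} the limit exists because the unit ball is weakly compact. Here the discrete solutions are the roots of $\mu$, and their compactness has to be produced.

This is hardest when $G$ is disconnected. The center of $G^0$ need not be central in $G$, so the Fourier components of $\mu$ along it are coupled into matrices. Cyclic permutation of the factors of $\nu^N$ controls the traces of these matrices, but not their nilpotent parts. To control the latter we use two arithmetic facts: Euler's function satisfies $\liminf\varphi(M)/M=0$, and the reciprocals of the primes have an infinite sum.

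{\bf Overview of the paper.} Section \ref{sec:prelim} collects facts on measures, roots and Lie groups. In Section \ref{sec:center} we conjugate the roots so that they become tight modulo the center of $G^0$. This is a version of the conjugation theorem of \cite{DM07}, which we prove in the form we need.

Section \ref{sec:matrices} contains the main new argument, an analysis of long products of matrices of measures on a vector space. In Section \ref{sec:tame} we use it to show that the conjugating elements can be chosen to fix $\mu$. Fourier analysis along the center was used for the embedding problem in \cite{DGS}, and products of rotated copies of a measure were studied by Dani and Schmidt \cite{DS}.

Section \ref{sec:extension} deals with the passage from rational to real times. The main theorem and the counterexample are in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

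\subsection{Tightness}

We identify $g\in G$ with the point mass at $g$, and we call a subset of $G$ \emph{bounded} if it is relatively compact. The space $P(G)$ is metrizable, convolution is jointly continuous, and a family is relatively compact if and only if it is tight. We use the following facts from \cite[Chapter III]{Par} and \cite[Chapter I]{Heyer}.
\begin{itemize}
\item[(M1)] If two of the countable families $\{\alpha_j\}$, $\{\beta_j\}$, $\{\alpha_j\beta_j\}$ are tight, so is the third. If $\{\alpha_j\beta_j\}$ is tight, there are $u_j,u_j'\in G$ such that $\{\alpha_ju_j\}$ and $\{u_j'\beta_j\}$ are tight.
\item[(M2)] The idempotents of $P(G)$ are the normalized Haar measures $\omega_K$ of the compact subgroups $K$.
\end{itemize}
We write $\St(\mu)$ for the closed subgroup $\{g\in G: g\mu g^{-1}=\mu\}$.

\subsection{Root sequences}

\begin{defin}
A \emph{root sequence} for $\mu$ is a sequence $\{\nu_i\}$ in $P(G)$, together with integers $N_i$, such that $\nu_i^{N_i}=\mu$ and every positive integer divides $N_i$ for all large $i$. A \emph{thinning} of it is a root sequence obtained by passing to a subsequence and replacing each $\nu_i$ by $\nu_i^{m_i}$, where $m_i$ divides $N_i$.

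A sequence of measures $\nu_i$ with attached integers $N_i$ is \emph{tame} if the family $\{\nu_i^k: i\geq1,\ 0\leq k\leq N_i\}$ is tight. It is \emph{tame modulo} a closed normal subgroup $E$ if its image in $G/E$ is tame.
\end{defin}

Thinning preserves tameness, and it can make $N_i$ grow as slowly as we please.

\begin{lemma}\label{lem:coset}
Let $\nu^N=\mu$, let $H$ be the closed subgroup generated by $\supp\mu$, and let $x\in\supp\nu$. Then $x$ normalizes $H$, $x^N\in H$, and $\supp\nu\subseteq xH$.
\end{lemma}
\begin{proof}
The products of $N$ points of $\supp\nu$ form a dense subset of $\supp\mu$. For $g\in\supp\nu$ the elements $x^N$, $x^{N-1}g$, $gx^{N-1}$ lie in $H$, hence so do $x^{-1}g$ and $gx^{-1}$. If $h=g_1\cdots g_N$ with $g_j\in\supp\nu$, then $x^{-1}hx=(x^{-1}g_1)(g_2\cdots g_Nx)$ and $xhx^{-1}=(xg_1\cdots g_{N-1})(g_Nx^{-1})$ lie in $H$.
\end{proof}

\begin{lemma}\label{lem:idem}
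Every tame root sequence has a thinning that converges to an idempotent. If a tame root sequence for $\mu$ converges to $\omega_K$, then $\mu=\omega_K\mu=\mu\omega_K$, and $\nu_i^{N_i-n}\to\mu$ for every $n$. If moreover $G$ is finite, then $1-\nu_i(K)=O(1/N_i)$.
\end{lemma}
\begin{proof}
We may assume that $\nu_i\to\alpha$. The powers of $\alpha$ form a relatively compact semigroup, so some sequence $\alpha^{m_n}$ converges to an idempotent. Choose $i_n$ increasing so fast that $n!\,m_n$ divides $N_{i_n}$ and $\nu_{i_n}^{m_n}$ is within $1/n$ of $\alpha^{m_n}$. This gives the thinning.

Suppose that $\nu_i\to\omega_K$. Splitting off one factor on either side shows that every limit point $\beta$ of $\nu_i^{N_i-n}$ satisfies $\beta=\omega_K\beta=\beta\omega_K$. Since $\omega_K\beta=\mu$, the second assertion follows.

Let $G$ be finite, and view measures as operators on $\ell^2(G)$. The spectrum of $\nu_i$ splits into a part near $0$ and a part near $1$. Let $e_i\to\omega_K$ be the Riesz projection of the latter. Then $\mu=\nu_i^{N_i}$ is invertible on the range of $e_i$, and its spectral radius on the kernel of $e_i$ tends to $0$. So for large $i$, $e_i$ is the Riesz projection of the nonzero spectrum of $\mu$, and therefore $e_i=\omega_K$. On the range of $\omega_K$, the operator $\nu_i$ is a stochastic matrix of size $d=|G/K|$ with diagonal entries $\nu_i(K)=1-\epsilon_i$. Its determinant is $1-d\epsilon_i+O(\epsilon_i^2)$, and the $N_i$-th power of this determinant is a nonzero constant. Hence $N_i\epsilon_i$ is bounded.
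\end{proof}

\subsection{Lie groups and algebraic groups}

We use the following standard results.
\begin{itemize}
\item[(L1)] The center of a connected Lie group is compactly generated \cite[Chapter XVI]{Hoch}. A compactly generated abelian Lie group $E$ has a largest compact subgroup $E_c$, and $E/E_c\cong\R^p\times\Z^q$.
\item[(L2)] A Lie group $L$ with finitely many components has a compact subgroup $K$ containing a conjugate of every compact subgroup. If $R$ is a closed connected normal subgroup with $L/R$ compact, then $L=KR$ \cite[Chapter XV]{Hoch}.
\item[(L3)] Given a compact subgroup $L$ of a Lie group and a neighborhood $V$ of the identity, there is a neighborhood of $L$ such that every compact subgroup contained in it is conjugated into $L$ by an element of $V$ \cite[\S5.3]{MZ}.
\item[(L4)] Real algebraic groups have finitely many components. Their quotients by normal algebraic subgroups have finite index in real algebraic groups. Algebraic homomorphisms between such groups have closed range, so the injective ones are proper. The commutator group of an analytic subgroup of $GL_n(\R)$ is the identity component of its own Zariski closure (Chevalley). See \cite{Borel} and \cite[\S2]{DM92}.
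\end{itemize}

\begin{lemma}\label{lem:finite}
Let $R$ be a closed connected normal subgroup of a Lie group $Q$. Let $\Phi_i$ be finite subgroups of $Q$ whose images in $Q/R$ lie in a fixed compact set. Then, along a subsequence, there are $r_i\in R$ such that the groups $r_i^{-1}\Phi_ir_i$ lie in a fixed compact set.
\end{lemma}
\begin{proof}
Along a subsequence the images converge, in the Hausdorff metric, to a compact subgroup of $Q/R$. Let $L$ be its preimage in $Q$. By (L3), $u_i^{-1}\Phi_iu_i\subseteq L$ for a bounded sequence $u_i\in Q$. By (L2), there are a compact $K\subseteq L$ and $s_i\in R$ with $s_i^{-1}u_i^{-1}\Phi_iu_is_i\subseteq K$. Take $r_i=u_is_iu_i^{-1}$.
\end{proof}

\section{Roots modulo the center}\label{sec:center}

\subsection{The strategy}

A tame root sequence yields, by diagonalization, a convolution semigroup over the positive rationals. Root sequences need not be tame: in the group of Euclidean motions, rotations of finite order about distant points are roots of the identity. We are free, however, to conjugate a root by an element of $\St(\mu)$, and we shall show that this freedom suffices. We first find conjugating elements that preserve $\mu$ only modulo the center of $G^0$. They will be corrected in Section \ref{sec:tame}.

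\subsection{Abelian normal subgroups}

\begin{lemma}\label{lem:abelian}
Let $E$ be a closed, normal, compactly generated abelian subgroup of a Lie group $L$. Let $\{\nu_i\}$ be a root sequence for $\mu\in P(L)$ which is tame modulo $E$.
\begin{enumerate}
\item If $E$ commutes with $\supp\mu$, there are $e_i\in E$ such that $\{e_i^{-1}\nu_ie_i\}$ is tame.
\item If the centralizer $L_1$ of $E$ has finite index, and $L$ is generated by $L_1$ and $\supp\mu$, then $\{\nu_i\}$ is tame.
\end{enumerate}
\end{lemma}
\begin{proof}
We omit the index $i$; all bounds are uniform in $i$ and $k$. By (M1), suitable left translates of the $\nu^k$ are tight. The translating elements are bounded modulo $E$. So for $0\leq k<N$ we can write $\nu^k=z_k\lambda_k$, with $z_k\in E$ and $\{\lambda_k\}$ tight.

(1) By Lemma \ref{lem:coset}, all points of $\supp\nu$ induce the same automorphism $a$ of $E$, and $a^N=1$. The automorphism $a^k$ is induced by the points of $\supp\lambda_k$, hence by an element of a fixed compact set. The measure $\nu^{k+l}=z_ka^k(z_l)\lambda_k\lambda_l$ also equals $z_{k+l}\lambda_{k+l}$ or $z_{k+l-N}\lambda_{k+l-N}\mu$. So, writing $E$ additively and reading indices modulo $N$,
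$$z_k+a^kz_l-z_{k+l}\quad\text{is bounded.}$$
Regard $E/E_c$ as a cocompact subgroup of a vector space, on which the $a^k$ are uniformly bounded linear maps. Average over $l$, and choose $e\in E$ at a bounded distance from the mean of the $z_l$. Then $z_k+a^ke-e$ is bounded, and $e^{-1}\nu^ke$ is the translate of $\lambda_k$ by this element.

(2) Since $\mu=(\nu^{N-k}z_k)\lambda_k$, the measures $\nu^{N-k}z_k$ are tight. Hence so are the measures $z_k^{-1}\mu z_k=\lambda_k\nu^{N-k}z_k$. It follows that $fz_k-z_k$ is bounded for every $f\in\Phi:=L/L_1$ of positive $\mu$-measure. These $f$ generate $\Phi$, so the same holds for all $f\in\Phi$. Summing over $f$, we see that $|\Phi|z_k$ is bounded modulo the fixed subgroup $E^\Phi$. By (L1) for $E/E^\Phi$, so is $z_k$. Thus $\{\nu_i\}$ is tame modulo the central subgroup $E^\Phi$, and (1) applies.
\end{proof}

\subsection{Conjugation of the roots}\label{subsec:conj}

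Let $G$ be a Lie group with finitely many components, and let $\{\nu_i\}$ be a root sequence for $\mu\in P(G)$. Let $Z$ be the center of $G^0$, with Lie algebra $\fz\subseteq\fg$, and let $F=G/G^0$. From now on, $H$ is the closed subgroup generated by $\supp\mu$ and $Z$. Lemma \ref{lem:coset} remains true for this $H$. It shows that $\nu_i^{|F|}$ is carried by $HG^0$. After a thinning we may therefore assume that
$$G=HG^0 .$$
Write $gY$ for $\Ad(g)Y$, and put
$$\fc=\{Y\in\fg: hY-Y\in\fz\text{ for all }h\in H\},\qquad \fc_0=\{Y\in\fg: hY=Y\text{ for all }h\in H\}.$$
Then $[\fc,\fc]\subseteq\fc_0\subseteq\fc$. Let $C_0\subseteq C$ be the corresponding analytic subgroups. We have
\begin{equation}\label{eq:twist}
\exp(Y)\,h\exp(-Y)=\exp(Y-hY)\,h,\qquad Y\in\fc,\ h\in H .
\end{equation}
Thus $C$ normalizes $H$ and centralizes it modulo $Z$, while $C_0\subseteq\St(\mu)^0$.

\begin{proposition}\label{prop:center}
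Along a subsequence, there are $c_i\in C$ such that $\{c_i^{-1}\nu_ic_i\}$ is tame modulo $Z$.
\end{proposition}
\begin{proof}
Let $\bG$, $\bG_0$ and $\bG'$ be the Zariski closures in $GL(\fg)$ of $\Ad G$, $\Ad G^0$ and $\Ad[G^0,G^0]$. Let $\cA\subseteq\operatorname{End}(\fg)$ be the linear span of $\Ad H$, and let $\bN$ be the normalizer of $\cA$ in $\bG$. Let $\bN_1$ be the centralizer of $\cA$ in $\bN$, put $\bC=\bN_1\cap\bG'$, and let $\bM$ be the centralizer of $\bC$ in $\bN$. The last three groups are normal in $\bN$. The measures $\tilde\nu_i=\Ad\nu_i$ form a root sequence on $\bN$ for $\tilde\mu=\Ad\mu$, and $\tilde\mu$ is carried by $\bM$.

{\bf Step 1: $\{\tilde\nu_i\}$ is tame modulo $\bC$.} By (M1) there are $u,u'\in\bN$, depending on $i$ and $k$, such that $\tilde\nu^ku$ and $u'\tilde\nu^k$ are tight. A fixed compact set has mass more than $1/2$ for both, so there are $x\in\bN$ with $xu$ and $u'x$ bounded. Then $\tilde\nu^kx^{-1}$ and $x^{-1}\tilde\nu^k$ are tight, and by (M1) so are $x\tilde\nu^{N-k}$ and $\tilde\nu^{N-k}x$. Multiplying these, we find that $x\tilde\mu x^{-1}$ and $x^{-1}\tilde\mu x$ are tight.

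It follows that conjugation by $x^{\pm1}$ is uniformly bounded on the span of $\supp\tilde\mu$. Otherwise, a limit of the normalized conjugations would be a nonzero linear map on this span that vanishes $\tilde\mu$-almost everywhere. The span generates the finite dimensional algebra $\cA$, so the $x$ act as a bounded subset of $GL(\cA)$. By (L4), $\{\tilde\nu_i\}$ is tame modulo $\bN_1$. It is also tame in $\bG/\bG'$, by Lemma \ref{lem:abelian}(2) with $E=\bG_0/\bG'$. By (L4) again, it is tame modulo $\bC$, and hence modulo $\bC^0$.

{\bf Step 2: conjugation by $\bC^0$ makes it tame.} In $Q=\bN/\bM$ the image of $\tilde\nu_i$ is a point of finite order, by Lemma \ref{lem:coset}. Apply Lemma \ref{lem:finite} to the cyclic groups generated by these points, with $R$ the image of $\bC^0$. After passing to a subsequence and conjugating by elements of $\bC^0$, we have a root sequence for $\tilde\mu$ that is tame modulo $\bM$ as well as modulo $\bC$. It is then tame modulo the abelian group $(\bC\cap\bM)^0$, which commutes with $\supp\tilde\mu$. Lemma \ref{lem:abelian}(1) completes this step.

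{\bf Step 3: return to $G$.} By (L4), $\bC^0\subseteq(\bG')^0=\Ad[G^0,G^0]$. An operator $\operatorname{ad}Y$ commutes with $\Ad H$ exactly when $Y\in\fc$, so also $\bC^0\subseteq\Ad C$. The conjugating elements of Step 2 can thus be written as $\Ad c_i=\Ad c_i'$, where $c_i\in C$, $c_i'\in[G^0,G^0]$, and $c_i\equiv c_i'$ modulo $Z$.

Let $D$ be the closure of $[G^0,G^0]$. By Lemma \ref{lem:abelian}(2), $\{\nu_i\}$ is tame modulo $D$. So $\{c_i'^{-1}\nu_ic_i'\}$ is tame both in $G/D$ and in $GL(\fg)$. Now $\Ad$ maps $D$ onto the closed group $(\bG')^0$, with kernel $D\cap Z$. Hence a subset of $G$ that is bounded in $G/D$ and in $GL(\fg)$ is bounded modulo $Z$.
\end{proof}

\section{Twisted products of matrices of measures}\label{sec:matrices}

Fix a free ultrafilter on the set of indices $i$. In this section and the next, ``$\lim$'', ``$o(\cdot)$'' and ``almost all $i$'' refer to it, while arrows denote ordinary convergence. For sequences of measures, $\alpha\approx\beta$ means that $\lim\|\alpha_i-\beta_i\|=0$ in total variation. We often omit the index $i$, and we write $\ee(t)=\exp(\sqrt{-1}\,t)$.

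\subsection{The setting}

Let $U$ be a finite dimensional real vector space. The group $GL(U)$ acts on $U^*$ on the right, by composition. Let $\lambda$ be a square matrix of finite positive measures on $U^*$. For $a\in GL(U)$, denote its image under $a$ by $\lambda a$, and put
$$\lambda^{[k]}=(\lambda a^{k-1})*\cdots*(\lambda a)*\lambda ,$$
where $*$ is matrix convolution. If $a^N=1$ and $m=\lambda^{[N]}$, then $m^{*n}=\lambda^{[nN]}$, and applying $a$ permutes the factors cyclically. Hence
\begin{equation}\label{eq:trace}
\text{the measures }\tr m^{*n}\text{ are invariant under }a .
\end{equation}

We are given integers $N_i$, as in a root sequence, and the following data.
\begin{itemize}
\item[(H1)] A compact connected group $B\subseteq GL(U)$ without nonzero fixed vectors, and elements $a_i\in B$ with $a_i^{N_i}=1$. For every $q\geq1$ and every infinite set $S$ of indices, $\{a_i^q:i\in S\}$ generates a dense subgroup of $B$.
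\item[(H2)] Matrices $\lambda_i$, indexed by a finite set $\cO$, such that $\lambda_i^{[N_i]}=m$ does not depend on $i$. The product is formed with $a_i$.
\item[(H3)] A partition of $\cO$ into \emph{classes}. The matrices $P_i$ of total masses of $\lambda_i$ are doubly stochastic, and their entries between different classes are $O(1/N_i)$. They converge to the block diagonal matrix $\bar P$ whose entries on a class $\Omega$ equal $1/|\Omega|$.
\end{itemize}
It follows that $\lim P_i^{k_i}=\bar P$ whenever $1\leq k_i=o(N_i)$.

For $p\in U^*$ and $v\in U$ put $|v|_p=\max_{b\in B}|\langle p,bv\rangle|$. A sequence $\{v_i\}$ in $U$ is \emph{divergent} if $|v_i|_p\to\infty$ for every $p\neq0$. The Fourier transform is $\hat\sigma(v)=\int\ee(\langle p,v\rangle)\,d\sigma(p)$.

\begin{lemma}\label{lem:RL}
Let $\sigma$ be a complex measure on $U^*$ which is absolutely continuous with respect to a finite $B$-invariant measure. Then $\sigma$ has no atom other than $0$, and $\hat\sigma(v_i)\to\sigma(\{0\})$ for every divergent sequence.
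\end{lemma}
\begin{proof}
Nonzero orbits of $B$ are infinite, which gives the first claim. For the second, by invariance and dominated convergence, it suffices to show that
$$\int_B\psi(b)\,\ee(\langle p,bv_i\rangle)\,db\to0$$
for $p\neq0$ and $\psi\in L^1(B)$. The functions $b\mapsto\langle p,bv_i\rangle/|v_i|_p$ have norm one and lie in a finite dimensional space of real analytic functions of mean zero. Every subsequence thus has a further subsequence converging smoothly to a nonconstant analytic function, whose critical set is null. Approximate $\psi$ in $L^1$ by smooth functions supported away from this set, and integrate by parts.
\end{proof}

\begin{lemma}\label{lem:TV}
Let $\sigma$ be a finite positive measure on $U^*$ such that $\sigma a_i^{k_i}\approx\sigma$ whenever $1\leq k_i=o(N_i)$. Then $\sigma$ is absolutely continuous with respect to $\int_B\sigma b\,db$.
\end{lemma}
\begin{proof}
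The function $\rho(b)=\|\sigma b-\sigma\|$ is subadditive, symmetric and lower semicontinuous on $B$. It suffices to prove that it is continuous at $1$, for then $\sigma$ is a norm limit of measures $\int\psi(b)\,\sigma b\,db$.

Let $\epsilon>0$. Considering the least $k$ with $\rho(a_i^k)>\epsilon$, we find $\delta>0$ such that, for almost all $i$, $\rho(a_i^k)\leq\epsilon$ for $0\leq k\leq\delta N_i$. Let $A$ be the Hausdorff limit of the groups $\langle a_i\rangle$. The limit of the sets $\{a_i^k:0\leq k\leq\delta N_i\}$ is closed, and finitely many of its translates cover $A$. So it has interior in $A$, and $\rho\leq2\epsilon$ near $1$ in $A$.

Let $\mathfrak a\subseteq\mathfrak b$ be the Lie algebras of $A$ and $B$, and let $\mathfrak n$ be the ideal generated by $\mathfrak a$. Then $\mathfrak n=\mathfrak a+[\mathfrak b,\mathfrak n]$, and $[\mathfrak b,\mathfrak n]$ is a semisimple ideal. Hence $\mathfrak n$ is the Lie algebra of a compact normal subgroup $B_1\supseteq A^0$. In $B/B_1$ the groups $\langle a_i\rangle$ converge to a finite group, of order $q$ say. A Lie group has no small subgroups, so $a_i^q\in B_1$ for almost all $i$. By (H1), $\mathfrak n=\mathfrak b$.

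Consider the span of the subspaces $\Ad(b)\mathfrak a$, where $b$ runs over the words of length at most $j$ in those $a_i$ with $\rho(a_i)\leq\epsilon$. These spans increase with $j$ and stabilize at some $j\leq d:=\dim B$. By (H1) the stable span is $B$-invariant, so it is $\mathfrak b$. Thus $\mathfrak b$ has a basis of vectors $X=\Ad(b)X'$, with $X'\in\mathfrak a$ and $\rho(b)\leq d\epsilon$. For these, $\rho(\exp tX)\leq(2d+2)\epsilon$ when $t$ is small. Coordinates of the second kind give $\rho\leq d(2d+2)\epsilon$ near $1$ in $B$.
\end{proof}

\subsection{An arithmetic lemma}

Let $\mathcal V$ be the group of sequences in $U$, two sequences being identified if they agree for almost all $i$. The group ring $\mathcal R=\Z[\Q/\Z]$ acts on $\mathcal V$ by
$$[r]v=\{a_i^{rN_i}v_i\}.$$

\begin{lemma}\label{lem:arith}
Let $\Delta:\mathcal V\to[0,\infty)$ be subadditive, with $\Delta(0)=0$ and $\Delta(-v)=\Delta(v)$. Suppose that $\sum\Delta([r]v)^2<\infty$, where $r$ runs over the rational points of some nonempty open arc of $\R/\Z$. Then $\Delta(v)=0$.
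\end{lemma}
\begin{proof}
Let $\zeta_{i,1},\ldots,\zeta_{i,d}$ be the eigenvalues of $a_i$. The formula $\chi_j(r)=\lim\zeta_{i,j}^{rN_i}$ defines characters of $\Q/\Z$, and each limit is attained for almost all $i$. Extend the $\chi_j$ to ring homomorphisms on $\mathcal R$. Since $a_i$ is diagonalizable, $\bigcap_j\ker\chi_j$ annihilates $\mathcal V$.

We first spread the summability over the whole circle. Choose $M$ such that $d\varphi(M)/M$ is less than the length of the arc. The numbers $\chi_j(1/M)$ are $M$-th roots of unity, so they are roots of a monic integer polynomial of degree $D\leq d\varphi(M)$. Therefore each $[k/M]$ acts on $\mathcal V$ as an integer combination of the $[j/M]$ with $0\leq j<D$. This gives a constant $c$ such that
$$\Delta([r+k/M]v)\leq c\sum_{j=0}^{D-1}\Delta([r+j/M]v),\qquad r\in\Q,\ 0\leq k<M .$$
Choose $r_0$ with $[r_0,r_0+D/M)$ inside the arc. Squaring and summing over $k$ and over $r\in[r_0,r_0+1/M)$, we obtain
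\begin{equation}\label{eq:l2}
\sum_{r\in\Q/\Z}\Delta([r]v)^2<\infty .
\end{equation}

We now show, by induction on $n\leq d$, that $\Delta(v)=0$ whenever $v$ satisfies \eqref{eq:l2} and is annihilated by $\bigcap_{j\leq n}\ker\chi_j$. For $n=0$ the hypothesis says that $v=0$. Let $n\geq1$ and $x\in\ker\chi_n$. Then $xv$ satisfies \eqref{eq:l2} and is annihilated by $\bigcap_{j<n}\ker\chi_j$, so $\Delta(xv)=0$.

Suppose that $\chi_n(1/q)=1$ for infinitely many primes $q$. Taking $x=[1/q]-[0]$ gives $\Delta([1/q]v)=\Delta(v)$ for these $q$, and \eqref{eq:l2} forces $\Delta(v)=0$. Otherwise, for all large primes $q$ we may take $x=\sum_{j=0}^{q-1}[j/q]$. Subadditivity and the Cauchy--Schwarz inequality then give
$$\frac{\Delta(v)^2}{q}\leq\sum_{j=1}^{q-1}\Delta([j/q]v)^2 .$$
The sum of the right hand sides over $q$ is finite by \eqref{eq:l2}, whereas $\sum1/q=\infty$. So $\Delta(v)=0$.
\end{proof}

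\subsection{Coherent classes}

Let $\kappa_i$ be either $\lambda_i$ or its atomic part $\lambda_i^{\at}$, and fix $v\in\mathcal V$. By an \emph{interval} we mean a sequence $I$ of nonempty intervals $I_i=[j_i,k_i)$ of integers whose \emph{length} $\lim|I_i|/N_i$ is finite. It is \emph{short} if its length is zero, and \emph{long} otherwise. Put
$$T_I=\lim\ \hat\kappa_i(a_i^{k_i-1}v_i)\cdots\hat\kappa_i(a_i^{j_i}v_i).$$
Each factor is dominated entrywise by $P_i$, and so is a contraction on $\ell^2(\cO)$. For short $I$ we have $|T_I|\leq\bar P$ entrywise. We call a class $\Omega$ \emph{coherent} for $(\kappa,v)$ if $|T_I|=\bar P$ on $\Omega\times\Omega$ for every short $I$.

\begin{lemma}\label{lem:rank}
\begin{enumerate}
\item If $\Omega$ is not coherent and $I$ is long, then the rows and columns of $T_I$ indexed by $\Omega$ vanish.
\item The number of nonzero eigenvalues of $T_{[0,N)}$, counted with multiplicity, equals the number of coherent classes.
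\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that a row in $\Omega$ has norm $\delta>0$; columns are treated in the same way. Let $J$ be the top part of $I$ of length $\epsilon$. The same row of $T_J$ has norm at least $\delta$. Let $T_J^\Omega$ be defined like $T_J$, using only the $\Omega\times\Omega$ blocks of the factors. By (H3) it differs from the $\Omega$-rows of $T_J$ by $O(\epsilon)$. Fix $\epsilon$ so small that $T_J^\Omega\neq0$.

Let $I'=[j,j+k)$ be short, and put $\theta=\kappa^{[k]}$. For $v'\in\mathcal V$ define
$$\Delta(v')^2=\lim\frac12\sum_{\ell,\ell'\in\Omega}\iint\big|\ee(\langle p-p',v'\rangle)-1\big|^2\,d\theta_{\ell\ell'}(p)\,d\theta_{\ell\ell'}(p').$$
This function satisfies the assumptions on $\Delta$ in Lemma \ref{lem:arith}. Put $\beta=\lim\sum_{\ell,\ell'\in\Omega}\|\theta_{\ell\ell'}\|^2$, so that $\beta\leq1$. Expanding the square, we get
$$\|T^\Omega_{I'+rN}\|_{HS}^2=\beta-\Delta([r]a^jv)^2,\qquad r\in\Q .$$
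Modulo $N$, the intervals $I'+rN$ with $r\in\Q/\Z$ are pairwise disjoint, and for $r$ in some open arc they lie in $J$. So $\|T_J^\Omega\|^2$ is at most the product of any finitely many of the numbers $\beta-\Delta([r]a^jv)^2$ with $r$ in this arc. Hence $\beta=1$, and Lemma \ref{lem:arith} gives $\Delta(a^jv)=0$. Thus $\|T_{I'}^\Omega\|_{HS}=1$, which forces $|T_{I'}|=\bar P$ on $\Omega\times\Omega$. So $\Omega$ is coherent.

(2) Let $n$ be the number of coherent classes. Let $I$ be short, and let $I'$ be a short interval lying just below it. On a coherent class, all entries of $T_I$, $T_{I'}$ and $T_IT_{I'}$ have modulus $1/|\Omega|$. Equality in the triangle inequality shows that this block of $T_I$ has rank one. Splitting the top step off a long interval $I$ and using (1), we see that $\rk T_I\leq n$.

Next, for each $i$ consider the shortest integer interval on which some entry in a coherent block of the product has modulus less than $1/(2|\Omega|)$. These intervals, where they exist, cannot form a short interval. So there is $\epsilon>0$ such that all entries in the coherent blocks of $T_I$ have modulus at least $1/(2|\cO|)$ when $I$ has length at most $\epsilon$. The entries between different classes are $O(\epsilon)$. Choosing one index in each coherent class, we obtain a diagonally dominant submatrix once $\epsilon$ is small. So $\rk T_I=n$ for all long intervals of length at most $\epsilon$.

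Cut an arbitrary long interval into equal pieces of length at most $\epsilon/2$, and apply repeatedly the Frobenius inequality
$$\rk XYZ\geq\rk XY+\rk YZ-\rk Y .$$
It follows that $\rk T_I=n$ for every long $I$. In particular all the powers $T_{[0,N)}^{\,k}=T_{[0,kN)}$ have rank $n$, which proves (2).
\end{proof}

\subsection{Atoms}

We call a class, and each of its elements, \emph{atomic} if the class is coherent for $(\lambda^{\at},0)$.

\begin{lemma}\label{lem:atomic}
If $v$ is divergent, the classes coherent for $(\lambda,v)$ are exactly the atomic ones. If $\Omega$ is atomic, $\ell,\ell'\in\Omega$ and $1\leq k=o(N)$, then $\lambda^{[k]}_{\ell\ell'}\approx|\Omega|^{-1}\delta_p$ for suitable points $p=p_i$.
\end{lemma}
\begin{proof}
By \eqref{eq:trace} and (H1), the measures $t_n=\tr m^{*n}$ are $B$-invariant. Taking atomic parts respects convolution. So Lemma \ref{lem:RL} gives $\tr T_{[0,N)}^{\,n}=t_n(\{0\})$ for all $n$ in two cases: for $(\lambda,v)$ with $v$ divergent, and for $(\lambda^{\at},v)$ with $v$ arbitrary. By Lemma \ref{lem:rank}(2), all these pairs have the same number of coherent classes.

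If a class is coherent for $(\lambda^{\at},v)$, then on short intervals the atomic part carries all the mass in the limit. The class is therefore coherent for $(\lambda^{\at},0)$ and for $(\lambda,v)$. By counting, all the pairs above have the same coherent classes.

Let $\theta$ be the atomic part of $\lambda^{[k]}_{\ell\ell'}$. Since $\Omega$ is coherent for $(\lambda^{\at},v)$ for every $v$, we have $\lim\inf_{u\in U}|\hat\theta(u)|=1/|\Omega|$, the infimum being taken for each $i$. The mean value of $|\hat\theta|^2$ is the sum of the squared masses of the atoms. The total mass of $\lambda^{[k]}_{\ell\ell'}$ has limit $1/|\Omega|$, so the largest atom has the same limiting mass.
\end{proof}

For atomic $\ell$, let $\alpha^k(\ell)=\alpha_i^k(\ell)$ be the position of the dominant atom of $\lambda^{[k]}_{\ell\ell}$.

\begin{proposition}\label{prop:matrix}
Let $\ell,\ell'\in\cO$.
\begin{enumerate}
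\item The measure $m_{\ell\ell'}$ has at most one atom. If it has an atom $p$, then $\ell$ and $\ell'$ are atomic, and
$$pa_i-p=\alpha_i^1(\ell)-\alpha_i^1(\ell')\quad\text{for almost all }i .$$
\item Fix $n\geq1$. Let $\theta_i$ be translates of $(\lambda_i^{[N_i-n]})_{\ell\ell'}\,a_i^n$ which converge weakly to $m_{\ell\ell'}$. Let $\psi$ be a bounded continuous function on $U^*$ that vanishes at the atom of $m_{\ell\ell'}$, if there is one. Then for every divergent $v$,
$$\lim\int\psi(p)\,\ee(\langle p,v_i\rangle)\,d\theta_i(p)=0 .$$
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose first that $\ell$ or $\ell'$ is not atomic. Lemma \ref{lem:rank}(1), applied to $(\lambda^{\at},0)$, shows that $m_{\ell\ell'}$ has no atoms. For fixed $u\in U$ the sequence $v_i+u$ is divergent. The same lemma, applied to $(\lambda,v+u)$ and $I=[n,N)$, gives $\lim\hat\theta_i(v_i+u)=0$. So the weak limit of the tight sequence of complex measures $\ee(\langle\cdot,v_i\rangle)\theta_i$ is zero, and (2) follows.

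Now let $\ell$ and $\ell'$ be atomic, and let $1\leq k=o(N)$. For $\ell''$ in the class of $\ell$ we have
$$\lambda^{[k+1]}_{\ell\ell''}\geq(\lambda^{[k]}_{\ell\ell}\,a)*\lambda_{\ell\ell''}.$$
By Lemma \ref{lem:atomic}, the dominant atom on the left is the sum of the dominant atoms of the two factors on the right. Hence row $\ell$ of $\lambda^{[k+1]}$ is $\approx$ row $\ell$ of $\lambda$ translated by $\alpha^k(\ell)a$. In the same way, column $\ell'$ of $\lambda^{[k+1]}$ is $\approx$ column $\ell'$ of $\lambda a^k$ translated by $\alpha^k(\ell')$. Substituting these in
$$m=(\lambda^{[k+1]}a^{N-k-1})*\lambda^{[N-k-1]}=(\lambda^{[N-k-1]}a^{k+1})*\lambda^{[k+1]},$$
we obtain
\begin{equation}\label{eq:ends}
m_{\ell\ell'}\,a^k\approx(\lambda^{[N-k]}_{\ell\ell'}a^k)*\delta_{\alpha^k(\ell)},\qquad
m_{\ell\ell'}\approx(\lambda^{[N-k]}_{\ell\ell'}a^k)*\delta_{\alpha^k(\ell')} .
\end{equation}
Consequently
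\begin{equation}\label{eq:rot}
(m_{\ell\ell'}\,a^k)*\delta_{\alpha^k(\ell')}\approx m_{\ell\ell'}*\delta_{\alpha^k(\ell)} .
\end{equation}

Let $\sigma$ be the convolution of $m_{\ell\ell'}$ with its reflection. By \eqref{eq:rot}, Lemma \ref{lem:TV} applies to $\sigma$, and therefore so does Lemma \ref{lem:RL}. In particular $\sigma$ has no atom other than $0$, so $m_{\ell\ell'}$ has at most one atom. The formula in (1) is \eqref{eq:rot} with $k=1$.

The measure $\tau=\psi\,m_{\ell\ell'}$ has no atoms. Its convolution with its conjugate reflection is absolutely continuous with respect to $\sigma$, and has no mass at $0$. So $|\hat\tau(v_i)|^2\to0$. By \eqref{eq:ends}, $\theta_i\approx m_{\ell\ell'}*\delta_{t_i}$ for some $t_i\in U^*$. Unless $m_{\ell\ell'}=0$, weak convergence forces $\lim t_i=0$. The integral in (2) therefore equals $\ee(\langle t_i,v_i\rangle)\hat\tau(v_i)+o(1)$.
\end{proof}

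\section{Construction of a tame root sequence}\label{sec:tame}

We return to the notation of Subsection \ref{subsec:conj}. A bar denotes the image in $G/Z$, and $f(g)$ is the image of $g$ in $F$. The group $F$ acts on $Z$ and on $\fz$.

\subsection{The linear model}

Put $W=\fc/(\fz+\fc_0)$, and fix a linear section $s:W\to\fc$. The normalizer of $H$ acts on $W$, and both $H$ and $C$ act trivially. So all points of $\supp\nu_i$, or of a $C$-conjugate of it, act as one operator $a_i$, and $a_i^{N_i}=1$.

Let $\nu_i'$ be a $C$-conjugate of $\nu_i$, and let $G_i$ be the group generated by $H$ and $\supp\nu_i'$. It acts on $\fc_0$ through a finite group, so $\fz\cap\fc_0$ has a $G_i$-invariant complement $\mathfrak d_i$ in $\fc_0$. Using $s$, identify $\fc/\mathfrak d_i$ with $\fz\oplus W$. Then $G_i$ acts on this space by matrices
$$\pi_i(g)=\begin{pmatrix}f(g)&y(g)\\0&b(g)\end{pmatrix}.$$
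For $h\in H$ we have $b(h)=1$ and $y(h)w=hs(w)-s(w)$. Thus the restriction $\pi$ of $\pi_i$ to $H$ does not depend on $i$, and it is trivial on $Z$. It follows that $\pi_i(\nu_i')^{N_i}=\pi(\mu)$.

Let $U\subseteq W$ be a subspace invariant under all the $a_i$, and restrict these matrices to $\fz\oplus U$. They act on row vectors $(\ell,p)\in\fz^*\oplus U^*$ by
\begin{equation}\label{eq:row}
(\ell,p)\,\pi_i(g)=\big(\ell f(g),\ \ell y(g)+p\,b(g)\big).
\end{equation}
For an $F$-orbit $\cO\subseteq\fz^*$ and $\ell,\ell'\in\cO$, let $(\lambda_i)_{\ell\ell'}$ be the image, under $g\mapsto\ell y(g)$, of the restriction of $\nu_i'$ to $\{g:\ell f(g)=\ell'\}$. Define $m_{\ell\ell'}$ in the same way from $\mu$. By \eqref{eq:row}, the matrix obtained in this way from $\nu_i'^{\,k}$ is $\lambda_i^{[k]}$. In particular $\lambda_i^{[N_i]}=m$.

\begin{lemma}\label{lem:compact}
The operators $a_i$ lie in a compact subgroup of $GL(W)$.
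\end{lemma}
\begin{proof}
Take $U=W$. Let $t$ be a finite measure which is a positive combination of all the $\tr m^{*n}$, for the orbits of a basis of $\fz^*$. By \eqref{eq:trace} it is invariant under the $a_i$. The linear symmetries of a finite measure whose support spans the space form a compact group, by the normalization argument in Step 1 of Proposition \ref{prop:center}. So it suffices to show that $\supp t$ spans $W^*$.

Let $w$ annihilate $\supp t$, and let $\Sigma$ be the semigroup generated by $\supp\mu$. The cocycle $\xi(h)=y(h)w$ vanishes at every $h\in\Sigma$ with $f(h)=1$. Suppose that $h,h'\in\Sigma$ have the same image in $F$, and choose $h''\in\Sigma$ with the inverse image. From $\xi(hh'')=\xi(h'h'')=0$ we get $\xi(h)=\xi(h')$. So on $\Sigma$, $\xi$ comes from a cocycle of the finite group $F$, which is a coboundary. This means that $s(w)+z\in\fc_0$ for some $z\in\fz$, that is, $w=0$.
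\end{proof}

\subsection{Normalization}

Start with the elements $c_i$ of Proposition \ref{prop:center}. Since $[\fc,\fc]\subseteq\fc_0$, the exponential map induces a homomorphism of $\fc$ onto $C/C_0$. Choose $Y_i\in\fc$ with $c_i\in C_0\exp Y_i$, and let $w_i\in W$ be the image of $Y_i$. We make several thinnings, keeping $c_i$ and $w_i$.

First choose a thinning for which $\dim\Fix(a_i)$ is constant and as large as possible. Any further thinning then leaves $\Fix(a_i)$ unchanged for large $i$. Next choose a thinning for which the closed group $B$ generated by the $a_i$ is minimal. This is possible by Lemma \ref{lem:compact} and the descending chain condition for compact Lie groups. Every further thinning generates the same $B$. Raising the $a_i$ to the power $|B/B^0|$ shows that $B$ is connected.

Fix a $B$-invariant inner product on $W$, and let $w_i^0$ be the orthogonal projection of $w_i$ on $\Fix(a_i)$. By extracting limit directions one after another, we may assume that
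$$w_i-w_i^0=\sum_{j=1}^{d}t_{ij}w^{(j)}+O(1).$$
Here $d\geq0$, the $w^{(j)}$ are orthogonal to the $B$-fixed vectors, $t_{ij}\to\infty$, and $t_{i,j+1}/t_{ij}\to0$. Let $U$ be the span of the orbits $Bw^{(j)}$. It satisfies (H1). Let $u_i$ be the orthogonal projection of $w_i-w_i^0$ on $U$. Then
$$w_i=u_i+r_i+w_i^0,\qquad r_i\text{ bounded},\qquad u_i\perp\Fix(a_i).$$

The group generated by $H$ and $c_i^{-1}(\supp\nu_i)c_i$ acts on $\fc/\fz$ through a finite group. By averaging, $w_i^0$ has a lift $Y_i^0\in\fc$ which this group fixes modulo $\fz$. Then $\exp Y_i^0$ centralizes the group modulo $Z$. Write
$$c_i=d_i\exp(s(u_i))\,z_i\exp(s(r_i))\exp(Y_i^0),\qquad d_i\in C_0,\ z_i\in Z^0 .$$
Conjugation by the last three factors preserves tameness modulo $Z$, and $d_i\in\St(\mu)^0$. So, after replacing $\nu_i$ by $d_i^{-1}\nu_id_i$, we have that
\begin{equation}\label{eq:normal}
\nu_i':=\exp(-s(u_i))\,\nu_i\exp(s(u_i))\quad\text{is tame modulo }Z .
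\end{equation}

Assume that $U\neq0$. For each nonzero $p\in U^*$ there is $c>0$ such that $|u_i|_p\geq c\,t_{id}$ for large $i$. Thin so that $N_i/t_{id}\to0$. By Lemma \ref{lem:idem}, thin once more so that
$$\bar\nu_i'\to\omega_K$$
for a compact subgroup $K$ of $G/Z$. Then $\bar\mu$ is $K$-bi-invariant, so $K\subseteq\bar H$. The last part of Lemma \ref{lem:idem}, applied in $F$, shows that (H3) holds for every orbit $\cO$, the classes being the orbits of $f(K)$. All the results of Section \ref{sec:matrices} are now available.

Fix an integer $k\neq0$. For large $i$ we have $\Fix(a_i^k)=\Fix(a_i)$, so the vectors $a_i^{jk}u_i$, $0\leq j<N_i$, have sum zero. Telescoping gives $|u_i|_p\leq N_i|a_i^ku_i-u_i|_p$. Therefore
\begin{equation}\label{eq:div}
\{a_i^ku_i-a_i^lu_i\}_i\quad\text{is divergent whenever }k\neq l .
\end{equation}

\subsection{Correction of the conjugating elements}

\begin{lemma}\label{lem:linear}
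There is a linear map $\zeta:U\to\fz$ such that, for all $\ell\in\fz^*$ and $\ell'\in\ell F$, an atom of $m_{\ell\ell'}$ can only be located at $(\ell-\ell')\zeta$.
\end{lemma}
\begin{proof}
Take finitely many pairs $(\ell_j,\ell_j')$ for which $m_{\ell_j\ell_j'}$ has an atom $p_j$. The $\nu_i'$-measure of $G^0$ tends to $1/|f(K)|>0$. By Lemma \ref{lem:atomic}, outside a subset of $G^0$ of measure $o(1)$ we have $\ell y(g)=\alpha_i^1(\ell)$ for all $\ell$ among the $\ell_j,\ell_j'$. By Proposition \ref{prop:matrix}(1), for almost all $i$ there is thus a linear map $y_i$ with
$$p_ja_i-p_j=(\ell_j-\ell_j')\,y_i\quad\text{for all }j .$$
If $\sum\beta_j(\ell_j-\ell_j')=0$ for real numbers $\beta_j$, then $\sum\beta_jp_j$ is fixed by almost all the $a_i$, and so it is zero by (H1). Hence the assignment of the atom to $\ell-\ell'$ extends to a linear map $\fz^*\to U^*$. Let $\zeta$ be its transpose.
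\end{proof}

Let $\gamma$ be a character of $Z$, and define $\ell\in\fz^*$ by $\gamma(\exp z)=\ee(\langle\ell,z\rangle)$. Let $\mathcal F_\gamma$ be the space of continuous functions $\phi$ on $G$, compactly supported modulo $Z$, such that $\phi(zg)=\gamma(z)\phi(g)$ for $z\in Z$. Put
$$S_\ell=\{h\in H:\ \ell y(h)\in U^*\text{ is an atom of }m_{\ell,\ell f(h)}\}.$$
This is a closed $Z$-invariant set.

\begin{lemma}\label{lem:bessel}
If $\phi\in\mathcal F_\gamma$ vanishes on $S_\ell$, then $\int\phi\,d\mu=0$.
\end{lemma}
\begin{proof}
By uniform approximation we may assume that $\supp\phi$ is disjoint from $S_\ell$. Let $\epsilon>0$. The map $(g,g')\mapsto\phi(g\,\cdot\,g')$ is continuous for the supremum norm. So we can choose finitely many pairs $(\kappa_j,\kappa_j')$, $1\leq j\leq J$, of elements of $H$ lying over $K$, with the following property. Put $\phi_j=\phi(\kappa_j\,\cdot\,\kappa_j')$. Whenever $\bar g$ and $\bar g'$ are close enough to $K$, there is $j$ such that $f(g)=f(\kappa_j)$ and
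\begin{equation}\label{eq:net}
|\phi(ghg')-\chi\,\phi_j(h)|<\epsilon\quad\text{for all }h\in H,
\end{equation}
where $|\chi|=1$ and $\chi$ depends only on $g$, $g'$ and $f(h)$.

Put $\ell_j=\ell f(\kappa_j)$. Since $\pi(\kappa_j)\pi(\mu)\pi(\kappa_j')=\pi(\mu)$, formula \eqref{eq:row} shows that $\kappa_jS_{\ell_j}\kappa_j'\subseteq S_\ell$. Hence $\supp\phi_j$ is disjoint from $S_{\ell_j}$.

Let $X$ be the product of $N$ independent random elements of law $\nu'$. By \eqref{eq:twist} and \eqref{eq:normal}, the element $\exp(-y(X)u)X$ has law $\mu$. Thus
$$\int\phi\,d\mu=\mathbb E\big[\phi(X)\,\ee(-\langle\ell y(X),u\rangle)\big].$$

Fix $n\geq1$. By Lemma \ref{lem:idem}, $\bar\nu'^{\,N-n}\to\bar\mu$. So the coset of $H$ that carries $\nu'^{\,N-n}$ contains points $x_i$ tending to the identity. For $0\leq l\leq n$, split $X$ into its first $n-l$ factors, its next $N-n$ factors and its last $l$ factors. Moving $x_i$ from the second part to the third, we get
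$$X=A\,D\,A',$$
with independent factors. Here $D$ takes values in $H$ and has law $\nu'^{\,N-n}x_i^{-1}$, which does not depend on $l$. The law of $\bar D$ tends to $\bar\mu$, the laws of $\bar A$ and $\bar A'$ tend to measures carried by $K$, and $b(A')=a^{l-n}$. By \eqref{eq:row},
$$\ell y(X)=\ell f(A)\,y(D)\,a^{l-n}+\big(\text{a function of }A,\ A'\text{ and }f(D)\big).$$
Condition on $A$ and $A'$, and use \eqref{eq:net}. With $e_l(p)=\ee(-\langle p,a^{l-n}u\rangle)$, we obtain for every $l$
\begin{equation}\label{eq:each}
\Big|\int\phi\,d\mu\Big|\leq\epsilon+o(1)+\sum_{j=1}^J\sum_{f\in F}|I_{j,f,l}|,
\end{equation}
where
$$I_{j,f,l}=\mathbb E\big[1_{\{f(D)=f\}}\,\phi_j(D)\,e_l(\ell_jy(D))\big].$$

Fix $j$ and $f$, and put $\ell'=\ell_jf$. Let $\theta_i$ be the law of $\ell_jy(D)$ on the event $\ell_jf(D)=\ell'$. By \eqref{eq:row}, it is a translate of $\lambda^{[N-n]}_{\ell_j\ell'}a^n$, and it converges weakly to $m_{\ell_j\ell'}$. The values of $\ell_jy(h)$, for $h\in H\cap\supp\phi_j$ with $f(h)=f$, form a compact set containing no atom of $m_{\ell_j\ell'}$. Let $\psi:U^*\to[0,1]$ be continuous, equal to $1$ on this set and to $0$ at the atom. For suitable constants $\epsilon_l$ of modulus one, the Cauchy--Schwarz inequality gives
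$$\sum_{l=0}^n|I_{j,f,l}|\leq\|\phi\|_\infty\Big(\int\psi\,\Big|\sum_{l=0}^n\epsilon_le_l\Big|^2d\theta_i\Big)^{1/2}\leq\|\phi\|_\infty\sqrt{n+1}+o(1).$$
In the last step the cross terms are $o(1)$, by \eqref{eq:div} and Proposition \ref{prop:matrix}(2). Averaging \eqref{eq:each} over $l$, we arrive at
$$\Big|\int\phi\,d\mu\Big|\leq\epsilon+\frac{J\,|F|\,\|\phi\|_\infty}{\sqrt{n+1}} .$$
Since $J$ does not depend on $n$, we may let $n\to\infty$ and then $\epsilon\to0$.
\end{proof}

\begin{theorem}\label{thm:tame}
Let $G$ be a Lie group with finitely many components, and let $\mu\in P(G)$. Every root sequence for $\mu$ has a thinning $\{\nu_i\}$ such that $\{g_i^{-1}\nu_ig_i\}$ is tame for suitable $g_i\in\St(\mu)^0$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:abelian}(2), it is enough to achieve tameness modulo $Z$. If $U=0$, this is \eqref{eq:normal}. Otherwise put $\tilde s=s+\zeta$ on $U$, with $\zeta$ as in Lemma \ref{lem:linear}. For $u\in U$ and $h\in S_\ell$ we have
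$$\langle\ell,h\tilde s(u)-\tilde s(u)\rangle=\langle\ell y(h),u\rangle-\langle\ell-\ell f(h),\zeta(u)\rangle=0 .$$
Let $\tau$ be conjugation by $\exp\tilde s(u)$, and let $\phi\in\mathcal F_\gamma$. By \eqref{eq:twist}, the function $\phi\circ\tau-\phi\in\mathcal F_\gamma$ vanishes on $S_\ell$. By Lemma \ref{lem:bessel}, $\mu$ and $\tau(\mu)$ agree on $\mathcal F_\gamma$, for every $\gamma$.

For $\psi\in C_c(G)$, the function $g\mapsto\int_Z\psi(zg)\overline{\gamma(z)}\,dz$ belongs to $\mathcal F_\gamma$. So the continuous integrable function $z\mapsto\int\psi(zg)\,d(\mu-\tau(\mu))(g)$ on $Z$ has zero Fourier transform, and vanishes. Hence $\tau(\mu)=\mu$, and $\exp\tilde s(U)\subseteq\St(\mu)^0$.

Since $\exp\tilde s(u_i)$ and $\exp s(u_i)$ agree modulo $Z$, the theorem follows from \eqref{eq:normal}.
\end{proof}

\section{Extension of rationally parameterized convolution semigroups}\label{sec:extension}

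The next result is essentially classical; compare \cite[\S3.5]{Heyer}. We include a proof, which uses the usual averaging argument for approximate homomorphisms of abelian groups.

\begin{proposition}\label{prop:extension}
Let $G$ be a locally compact group. Let $\mu_r\in P(G)$, for rational $r>0$, satisfy $\mu_r\mu_{r'}=\mu_{r+r'}$, and suppose that $\{\mu_r:r\leq1\}$ is tight. Then there are a continuous convolution semigroup $\{\alpha_t\}$ and an element $x\in G$, commuting with every $\alpha_t$, such that $\mu_1=\alpha_1x$. If $G$ is a Lie group, then $\mu_1$ is embeddable.
\end{proposition}
\begin{proof}
For $t\geq0$ let $S_t$ be the set of limits of sequences $\mu_{r_n}$ with $r_n\to t$. These sets are nonempty and compact, their elements commute, and $S_tS_{t'}\subseteq S_{t+t'}$. Given two sequences tending to $0$, we may pass to subsequences so that one lies below the other. It follows that each element of $\Gamma:=S_0$ divides every other, so $\Gamma$ is a compact abelian group. Let $\omega_K$ be its identity.

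For $t>0$, compare two sequences tending to $t$ with a third one lying below both. This shows that $\omega_K$ fixes $S_t$ pointwise and that $S_t$ is a single $\Gamma$-orbit. In particular, if $\Gamma$ is trivial, the semigroup extends continuously to $[0,\infty)$. By considering supports we see that every element of $\Gamma$ has the form $\omega_Kx=x\omega_K$. Thus $\Gamma$ is isomorphic to a compact subgroup of $N_G(K)/K$.

Let $\gamma(r)$ be a point of $\Gamma$ nearest to $\mu_r$. By compactness, as $r,r'\to0$,
$$\mu_r\gamma(r)^{-1}\to\omega_K,\qquad\gamma(r)\gamma(r')\gamma(r+r')^{-1}\to\omega_K .$$
Let $\chi:\Gamma\to\R/\Z$ be a character, and put $\psi=\chi\circ\gamma$. Choose a rational $h>0$ such that $\psi(r)+\psi(r')-\psi(r+r')$ is within $1/20$ of $0$ when $r+r'\leq2h$. Redefine $\psi$ on $\Q$ by $\psi(kh+r)=k\psi(h)+\psi(r)$, for $k\in\Z$ and $0<r\leq h$. Then $\psi(r)+\psi(r')-\psi(r+r')$ always has a representative $c(r,r')\in[-1/10,1/10]$. The identity
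$$c(r,r')+c(r+r',r'')=c(r',r'')+c(r,r'+r'')$$
holds modulo $\Z$, and therefore exactly. Let $u(r)$ be the value at $c(r,\cdot)$ of an invariant mean on $\Q$. Then $c(r,r')=u(r)+u(r')-u(r+r')$, so $\phi_\chi=\psi-u$ is a homomorphism $\Q\to\R/\Z$. The limit points of $\psi-\phi_\chi$ as $r\downarrow0$ form a subsemigroup of $\R/\Z$ contained in $[-1/10,1/10]$. Hence $\chi(\gamma(r))-\phi_\chi(r)\to0$.

This last property determines $\phi_\chi$ modulo the group of homomorphisms $r\mapsto tr$, $t\in\R$. That group is divisible, so it is a direct summand of $\operatorname{Hom}(\Q,\R/\Z)$, and we can choose $\phi_\chi$ additive in $\chi$. By duality there is a homomorphism $\gamma':\Q\to\Gamma$ with $\gamma(r)\gamma'(r)^{-1}\to\omega_K$. The semigroup $\alpha_r=\mu_r\gamma'(r)^{-1}$ tends to $\omega_K$ as $r\to0$, so it extends continuously. Writing $\gamma'(1)=\omega_Kx$, we get $\mu_1=\alpha_1x$.

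If $G$ is a Lie group, so is $\Gamma$. The element $\gamma'(1)$ has roots of all orders in $\Gamma$, so it lies in the torus $\Gamma^0$. It is therefore the value at time $1$ of a continuous one-parameter subgroup $\{\beta_t\}$, and $\{\alpha_t\beta_t\}$ embeds $\mu_1$.
\end{proof}

\section{Embedding of an infinitely divisible measure}\label{sec:main}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $G$ be an almost connected, second countable, locally compact group, and let $\mu\in P(G)$ be infinitely divisible. Then there are a continuous convolution semigroup $\{\alpha_t\}_{t\geq0}$ and an element $x\in G$, commuting with every $\alpha_t$, such that
$$\mu=\alpha_1x .$$
If $G$ is a Lie group, then $\mu$ is embeddable.
\end{theorem}
\begin{proof}
Choose a root $\nu_i$ of $\mu$ of order $N_i=i!$ for every $i$. By the Gleason--Yamabe theorem \cite{MZ}, there are compact normal subgroups $L_1\supseteq L_2\supseteq\cdots$ of $G$, with trivial intersection, such that each $G/L_j$ is a Lie group with finitely many components. Let $\mu^{(j)}$ be the image of $\mu$ in $G/L_j$, and let $J_j$ be the image of $\St(\mu^{(j)})^0$ in $G/L_1$. The $J_j$ are closed connected subgroups of a Lie group, and they decrease. So they are constant from some index $j_0$ on.

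Apply Theorem \ref{thm:tame} in $G/L_{j_0}$. After a thinning, we obtain $h_i\in J_{j_0}$ such that conjugation by $h_i$ makes the image of $\{\nu_i\}$ in $G/L_1$ tame. For fixed $i$, the sets
$$\{g\in G:\ gL_1=h_i,\ gL_j\in\St(\mu^{(j)})\},\qquad j\geq1,$$
are nonempty, compact and decreasing. Let $g_i$ belong to all of them. A measure on $G$ is determined by its images in the groups $G/L_j$, so $g_i\in\St(\mu)$. The root sequence $\{g_i^{-1}\nu_ig_i\}$ is tame modulo the compact group $L_1$, and hence tame.

By diagonalization there is a subsequence along which $g_i^{-1}\nu_i^{rN_i}g_i$ converges, for every rational $r>0$, to a measure $\mu_r$. Then $\mu_r\mu_{r'}=\mu_{r+r'}$, $\mu_1=\mu$, and $\{\mu_r:r\leq1\}$ is tight. Proposition \ref{prop:extension} completes the proof.
\end{proof}

The hypothesis on $G$ cannot be removed. The following construction uses roots of the kind called affine in \cite{DS}.

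\begin{theorem}\label{thm:example}
There is a one-dimensional Lie group carrying an infinitely divisible probability measure no translate of which is embeddable.
\end{theorem}
\begin{proof}
Let $\mathbb F$ be the free group on $\mathsf a$ and $\mathsf b$, and let $\T$ be the unit circle. Let $t\in\Q/\Z$ act on $\T\times\mathbb F$ by
$$(z,w)\mapsto\big(z\,\ee(2\pi t\,n(w)),\,w\big),$$
where $n(w)$ is the exponent sum of $\mathsf a$ in $w$. Put $G=(\T\times\mathbb F)\rtimes\Q/\Z$, with $\mathbb F$ and $\Q/\Z$ discrete.

Take two independent Poisson processes of rate one. Mark a point $\tau$ of the first by $(\ee(2\pi\tau),\mathsf a)$, and a point of the second by $(1,\mathsf b)$. Let $\lambda_{s,t}$ be the law of the product, in increasing order of time, of the marks in $(s,t]$. Put $\mu=\lambda_{0,1}$. Conjugation by $g_n=1/n\in\Q/\Z$ carries $\lambda_{s,t}$ to $\lambda_{s+1/n,\,t+1/n}$. Hence $(\lambda_{0,1/n}\,g_n)^n=\mu$, and $\mu$ is infinitely divisible.

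Every translate of $\mu$ is conjugate to a right translate. So suppose that $\mu_1=\mu x$ for a continuous convolution semigroup $\{\mu_t\}$. Its image in $\Q/\Z$ is a continuous family of point masses, and so is trivial. Thus the $\mu_t$ are carried by $\T\times\mathbb F$, and $x=(z_0,w_0)$. The image of the semigroup in the torsion free discrete group $\mathbb F$ is compound Poisson, so for all $t>0$ it has the same support, a submonoid. This support is $\mathbb F^+w_0$, where $\mathbb F^+$ is the monoid of positive words. It follows that $w_0$ and $w_0^{-1}$ are both positive, so $w_0=1$. A formal power series in $\mathsf a,\mathsf b$ has at most one $n$-th root with positive constant term. Hence the image of $\mu_{1/n}$ in $\mathbb F$ is $\exp\big((\mathsf a+\mathsf b-2)/n\big)$.

For $w\in\mathbb F^+$, let $c_w$ and $d_w$ be the integrals of $z$ over $\T\times\{w\}$ with respect to $\mu_1$ and $\mu_{1/n}$. Then $\sum c_ww=(\sum d_ww)^n$, and directly from the definition of $\mu$,
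$$c_1\neq0,\qquad c_{\mathsf a}=0,\qquad|c_{\mathsf{ab}}|=e^{-2}\Big|\int_0^1(1-\tau)\,\ee(2\pi\tau)\,d\tau\Big|=\frac{e^{-2}}{2\pi}.$$
The first two relations give $d_{\mathsf a}=0$, and so $c_{\mathsf{ab}}=n\,d_1^{\,n-1}d_{\mathsf{ab}}$. But $|d_1|\leq1$ and $|d_{\mathsf{ab}}|\leq1/(2n^2)$. Therefore $|c_{\mathsf{ab}}|\leq1/(2n)$ for every $n$, a contradiction.
\end{proof}

\end{document}
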